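# Minimal surface stackings of every multiplicity from a Coulomb gas of mixed sign

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a closed embedded two-sided minimal surface in a Riemannian three-manifold, and suppose that its Jacobi fields, if any, come from Killing fields. For every $m\ge3$ we prove that $m\Sigma$ is a limit of connected closed embedded minimal surfaces if and only if $\Sigma$ is unstable. The surfaces consist of $m$ sheets joined by $K$ catenoidal necks, and they exist for all large $K$. No symmetry, genericity or index bound is assumed. The necks form an equilibrium of a Coulomb gas in which adjacent layers attract, so its energy is unbounded in both directions. We find the equilibrium by a linking argument, with cycles supplied by rational differential forms whose poles lie only along attractive collisions. As applications, we stack the equator of $\mathbb S^3$ and the spherical self-shrinker any number $m\ge 3$ of times.

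## 1. Introduction

Huang and Venkatraman [HV] showed that, beyond leading order, the Steklov eigenvalues of a perforated manifold are governed by an indefinite Coulomb energy of the holes. They observe that an energy of the same kind locates the necks of a minimal surface doubling [CS], and they propose using such expansions variationally.

The geometric question behind doubling is which multiples $m\Sigma$ of a minimal surface are limits of connected embedded minimal surfaces. For $m=2$ all necks repel, and one can minimize their energy. For $m\ge3$, necks on opposite sides of a sheet attract, and there is no minimum. The constructions of such *stackings* known to us all use symmetry or a flat ambient space. Chu and Stern [CS, §1.3] ask for a variational method. We give one here.

### 1.1. Setup and main results

Let $\Sigma$ be a closed, connected, embedded, two-sided minimal surface in a smooth Riemannian three-manifold $(N,g)$. Its Jacobi operator and index form are
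$$L=\Delta+V,\qquad V=|A|^2+\operatorname{Ric}(\nu,\nu),\qquad Q(w)=\int_\Sigma|\nabla w|^2-V|w|^2 .$$
Our standing assumption is:

**(K)** Every element of $\ker L$ is the normal component of a Killing field defined near $\Sigma$.

This holds if $\Sigma$ is nondegenerate, and hence always in a bumpy metric. For unstable $\Sigma$, put $\Lambda=-\min\{Q(w):|w|\le1\}>0$ and fix a minimizer $U\ge0$. By Lemma 2.1, $\mu=\Lambda^{-1}V\,1_{\{U=1\}}\,dA$ is a probability measure.

The closest earlier result concerns multiplicity two.

**Theorem 1.1** ([CS, Theorem 1.1]). *For a $C^\infty$-generic metric on a closed three-manifold, and every two-sided embedded minimal surface $\Sigma$ of index one, $2\Sigma$ is a varifold limit of embedded minimal surfaces of unbounded genus.*

Our main result reaches all higher multiplicities, for a given metric and any index.

**Theorem 1.2** (Stackings of every multiplicity). *Let $\Sigma$ be unstable and satisfy (K), and let $m\ge3$. There are positive numbers $\lambda,\kappa_1,\dots,\kappa_{m-1}$ and, for every sufficiently large $K$, a connected closed embedded minimal surface $M_K\subset N$ with the following properties.*

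1. *$M_K$ consists of $m$ graphical sheets over $\Sigma$. Consecutive sheets are joined by catenoidal necks, $K$ in all. In particular $\chi(M_K)=m\chi(\Sigma)-2K$.*
2. *$M_K\to m\Sigma$ as varifolds, and*
$$|M_K|=m|\Sigma|-\exp\big(-(2\pi\lambda/\Lambda+o(1))K\big).$$
3. *The centers of the necks between sheets $l$ and $l+1$, each given mass $1/K$, converge weakly to $\kappa_l\mu$.*

**Corollary 1.3.** *Assume (K) and let $m\ge3$. Then $m\Sigma$ is a varifold limit of connected closed embedded minimal surfaces if and only if $\Sigma$ is unstable.*

**Corollary 1.4.** *Let $m\ge3$.*

1. *Let $\Sigma\subset\mathbb S^3$ be the equator or a Lawson surface $\xi_{\gamma,1}$. There are embedded minimal surfaces of every sufficiently large genus which converge to $m\Sigma$.*
2. *There are connected closed embedded self-shrinkers in $\mathbb R^3$ of every sufficiently large genus which converge to the spherical shrinker with multiplicity $m$.*

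**Remark 1.5.** The number $\lambda$ can be taken arbitrarily small. Hence the number of distinct stackings with $m$ sheets and $K$ necks tends to infinity with $K$. We make no claim about one-sided surfaces, surfaces violating (K), or higher dimensions.

### 1.2. Roadmap of the proof

*1.2.1. A global cell function.* A neck between sheets $l$ and $l+1$ carries a vector charge parallel to $\alpha_l=e_{l+1}-e_l\in\mathbb R^m$. Given the positions $p$ of the necks, we find their sizes and the heights of the sheets from a single equation on $\Sigma$. As in [HV], it perturbs a homogenized eigenvalue problem. The area then reduces to a function $\mathcal A(p)$ whose critical points give minimal surfaces. At short range the necks interact through
$$\sum_{i\ne j}q_i\cdot q_j\log\frac1{\operatorname{dist}(p_i,p_j)},\qquad q_i=\theta_{l(i)}\alpha_{l(i)} .$$
We can prescribe the numbers $\theta_l>0$ by choosing how many necks lie in each layer.

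*1.2.2. Collisions.* When a cluster $I$ collapses, the energy tends to $\pm\infty$ according to the sign of $W(I)=\sum_{i\ne j\in I}q_i\cdot q_j$. For generic $\theta$, a virial identity at a well-chosen scale keeps the interacting necks of an equilibrium a distance $K^{-P}$ apart. The necks are exponentially small, so this is enough for gluing.

*1.2.3. The linking cycle.* We take the first layer heavy and the others light. Then the necks can be grouped into molecules, each attractive, while any two together are repulsive. The energy is bounded below on a set $\mathcal Z$ of such arrangements.

The main step is to find a relative cycle which meets $\mathcal Z$ essentially, ends only at attractive collisions, and consists of well-distributed configurations. We obtain it by duality from an explicit rational form.

### 1.3. Literature review

Doubling goes back to Kapouleas and Yang [KY]. Our initial surfaces follow the linearized doubling method of [Ka, KM]. The Coulomb energy, the equilibrium measure and a polynomial separation estimate for doublings are due to Chu and Stern [CS]. The variational reduction follows the scheme of Floer and Weinstein [FW].

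Symmetric stackings were built over the Clifford torus by Wiygul [W], over the equatorial disc in [CSW], and over the shrinking plane in [SZ]; see also [Ko]. Traizet [T] found the balancing equations for several layers in $\mathbb R^3$.

The condition $W(I)\neq0$ and the use of linking come from the theory of point vortices of mixed sign; see [ABF] and its references. The theorem there excludes the sphere, and it does not provide the control as $K\to\infty$ that we need. The factors of our rational form are kernels of Dixon–Anderson type [An]. Counting poles along collision divisors is familiar from work on conformal blocks [R].

### 1.4. Organization of the paper

Section 2 fixes notation and the charges. Section 3 solves the cell problem, and Section 4 reduces the area to a function of the positions. Section 5 finds a critical point and proves the main results. Appendix A contains the linear estimate.

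## 2. Preliminaries

### 2.1. Notation and assumptions

Until Section 5.4, $\Sigma$ is unstable and $K$ is large.

1. Constants $C,c>0$ and the symbols $O,o$ are uniform in $K$ and in the positions of the necks. We write $X\lesssim Y$, or $X=O^*(Y)$, if $|X|\le CK^CY$. We put $\varepsilon=\exp(-\log^2K)$, so that $O^*(\varepsilon^c)=o(1)$. Homology has real coefficients.

2. In Fermi coordinates $g=g_z+dz^2$. Near a point of $\Sigma$ we use normal coordinates $y$, with $r=|y|$. There $g_z=\delta+O(r^2+|z|)$ and $\partial_yg_z=O(r+|z|)$. The graph of $w$ has area element $J\,dA$, where
$$J=\big(1-\tfrac12Vw^2+O(w^3)\big)\big(1+|\nabla w|^2_{g_w}\big)^{1/2}.\tag{2.1}$$

3. Fix a smooth radial probability density $\eta$ supported in the unit disc, and let $\eta_\rho=\rho^{-2}\eta(\cdot/\rho)$. Let $\sigma^\rho_x$ be the image of $\eta_\rho\,dy$ under $\exp_x$, and let $\sigma_x=\sigma_x^\varepsilon$. Comparing circular means gives, for $\varepsilon^2\le\rho\le\rho'\le c$,
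$$|\sigma_x^\rho(w)-\sigma_x^{\rho'}(w)|\le C\log K\,\|\nabla w\|_{L^2(B_{\rho'}(x))},\qquad \sigma_x^\rho(|w|)\le C\log K\,\|w\|_{H^1}.\tag{2.2}$$
Put $\Gamma=\eta_\varepsilon*\log|\cdot|$. Then $\Gamma\ge\log r$, with equality for $r\ge\varepsilon$. Define $\varepsilon'$, a fixed multiple of $\varepsilon$, by $\log\varepsilon'=\int\Gamma\eta_\varepsilon$.

4. Let $G$ be the reduced Green function, so that $-LG(\cdot,x)=2\pi\delta_x$ modulo $\ker L$. It is standard that $G$ is symmetric, $G+\log\operatorname{dist}$ is Lipschitz, and $|\nabla^jG|\le C\operatorname{dist}^{-j}$ for $j\ge1$. Put $G^\varepsilon(x,x')=\iint G\,d\sigma_xd\sigma_{x'}$. Both kernels $\mathcal G=G,G^\varepsilon$ satisfy
$$|\nabla\mathcal G|\le C/\operatorname{dist},\qquad |\nabla_1\mathcal G+\nabla_2\mathcal G|\le C\ \text{ in any normal chart}.\tag{2.3}$$
For $G^\varepsilon$, differentiate under the integral. Use that $\partial_x\exp_x(y)=\mathrm{id}+O(\varepsilon)$, and that the mean of $1/\operatorname{dist}$ is at most $C/\max(\operatorname{dist}(x,x'),\varepsilon)$. Also $|G^\varepsilon|\le C\log^2K$, and $G-G^\varepsilon=O^*(\varepsilon)$ in $C^1$ where $\operatorname{dist}\ge K^{-C}$.

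5. Let $\mathbb R^m_0$ be the span of $\alpha_1,\dots,\alpha_{m-1}$. Each neck $i$ has a layer $l(i)$, and we abbreviate $\alpha_i=\alpha_{l(i)}$, $\theta_i=\theta_{l(i)}$ and $q_i=\theta_i\alpha_i$. Necks in layer 1 are called *roots*. Two necks *interact* if $\alpha_i\cdot\alpha_j\ne0$, that is, if they share a sheet. For $p\in\Sigma^K$, let $d(p)$ be the least distance between interacting necks. For a set $I$ of necks, put
$$q(I)=\sum_{i\in I}q_i,\qquad W(I)=|q(I)|^2-\sum_{i\in I}|q_i|^2 .$$

### 2.2. The background measure

**Lemma 2.1.** *The function $U$ is positive and $C^1$, and $\mu$ is a probability measure with bounded density. For every $w\in H^1(\Sigma)$,*
$$Q(w)+\Lambda\int w^2d\mu=\int U^2|\nabla(w/U)|^2 .$$

*Proof.* $U$ solves the obstacle problem with upper obstacle $1$ and bounded right side $VU$. Hence $U\in W^{2,q}$ for all finite $q$, $LU\ge0$, and $LU=0$ on $\{U<1\}$ [KSt, Ch. IV]. Since $\Delta U=0$ almost everywhere on $\{U=1\}$, we get $LU=\Lambda\mu=\Lambda U\mu$. Testing with $U$ shows that $\mu$ has mass one. Harnack's inequality gives $U>0$, and the identity is the ground state substitution. ∎

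### 2.3. The charges

Given $\theta\in(0,\infty)^{m-1}$, define $\mathbf v=\sum\beta_l\alpha_l$ by $\alpha_l\cdot\mathbf v=\theta_l$. The inverse of the Gram matrix of the $\alpha_l$ has entries $\min(l,l')(m-\max(l,l'))/m>0$. Hence $\beta_l>0$. Put
$$\kappa_l=\lambda\beta_l/\theta_l,\qquad \mathbb M=\sum_l\kappa_l\,\alpha_l\otimes\alpha_l,\qquad \bar n_l=\frac{m\kappa_l}{(m-l+1)\kappa_1},$$
with $\lambda$ chosen so that $\sum\kappa_l=1$. Then $\mathbb M\mathbf v=\lambda\mathbf v$. In the basis $(\alpha_l)$ the matrix of $\mathbb M^{-1}$ is positive. By Perron–Frobenius, $\lambda$ is the least eigenvalue of $\mathbb M$ on $\mathbb R^m_0$, and it is simple.

Given $\vartheta>0$, a *molecule* is a set consisting of one root and $k_l$ necks in each layer $l\geq2$, where $\vartheta^{-1}\ge k_2\ge\dots\ge k_{m-1}\ge0$.

**Lemma 2.2.** *For every small $\vartheta>0$ there is $\theta$, arbitrarily close to $(1,\vartheta,\dots,\vartheta)$, such that:*

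1. *$|W(I)|\ge c|I|^2$ whenever $I$ contains an interacting pair.*
2. *Molecules $I$ with $|I|\ge2$ have $W(I)<0$, and any two molecules satisfy $q(I)\cdot q(I')>-W(I)$.*
3. *Any integers with $|n_l-\bar n_l|\le1$ satisfy $\vartheta^{-1}\ge n_2\ge\dots\ge n_{m-1}\ge1$.*

*Proof.* First take $\theta=(1,\vartheta,\dots,\vartheta)$. A molecule has $q(I)=(-1,\mathbf y)$, where $\mathbf y\in\mathbb R^{m-1}$ is nonnegative with sum one. Hence $q(I)\cdot q(I')\ge1$, and
$$W(I)=|\mathbf y|^2-1-2\vartheta^2\sum_{l\ge2}k_l .$$
This is negative if $|I|\ge2$. It is at least $\frac1{m-1}-1-2m\vartheta>-1$. Thus (2) holds.

Next, $\beta_l=\frac{m-l}m+O(\vartheta)$, so for $l\ge2$,
$$\vartheta\,\bar n_l=\frac{m(m-l)}{(m-1)(m-l+1)}+O(\vartheta).$$
The leading term lies in $(0,1)$ and decreases strictly with $l$. Thus (3) holds with room to spare. Both properties persist for nearby $\theta$.

Now keep $\theta_1=1$ and take $\theta_2,\dots,\theta_{m-1}$ algebraically independent. If $I$ contains an interacting pair, then $W(I)$ is a nonzero quadratic form in $\theta$ with integer coefficients, so $W(I)\ne0$. Moreover $|q(I)|\ge c|I|$, since the $\alpha_l$ are independent. This gives (1) for large $|I|$, and only finitely many compositions remain. ∎

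We fix such a $\theta$. Note that $\lambda\le\theta_2/\beta_2=O(\vartheta)$, which justifies Remark 1.5.

We now assign the necks to layers. A *block of depth* $k\in\{2,\dots,m-1\}$ has $m-l+1$ necks in layer $l$ for each $2\le l\le k$. A *packet* consists of $m$ roots and several blocks. Exactly $n_l$ of the blocks have depth at least $l$, where $|n_l-\bar n_l|\le1$. There are finitely many types of packets.

Take $\lfloor\kappa_1K/m\rfloor$ packets, the $\gamma$-th with $n_l=\lfloor\gamma\bar n_l\rfloor-\lfloor(\gamma-1)\bar n_l\rfloor$. Together they have between $\kappa_lK-C$ and $\kappa_lK$ necks in layer $l$. Add $O(1)$ spare roots to bring the total to $K$.

## 3. Estimates of a global cell function

Define
$$\mu_l=\frac1K\sum_{l(i)=l}\delta_{p_i},\qquad \mathcal D(p)^2=\sum_l\|\mu_l-\kappa_l\mu\|^2_{H^{-4}},\qquad \mathcal U=\{p\in\Sigma^K:\mathcal D<K^{-1/60}\}.$$
Collisions are allowed in $\mathcal U$. Write $[w]_i=\alpha_i\cdot\sigma_{p_i}(w)$. We seek heights $u:\Sigma\to\mathbb R^m_0$ and neck sizes $\tau_i>0$ with
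$$Lu=2\pi\sum_i\tau_i\alpha_i\sigma_{p_i},\qquad [u]_i=2\tau_iS_i,\qquad S_i:=\log(2\varepsilon'/\tau_i).\tag{3.1}$$
We also set
$$s_*=\frac{\pi\lambda}{\Lambda},\quad \Theta=\sum_l\kappa_l\theta_l^2,\quad E=\pi\sum_i\tau_i^2,\quad \mathcal H=\Theta K\log E,\quad a_{ij}=U(p_i)U(p_j)\,q_i\cdot q_j .$$

**Theorem 3.1.** *Problem (3.1) has a solution depending smoothly on $p\in\mathcal U$. There is a function $s(p)$ such that the following hold, with $\tau=2\varepsilon'e^{-sK}$ and $\delta=(\mathcal D+K^{-1})^{1/11}\log^2K$.*

1. *$|s-s_*|\le C\delta$ and $\mathcal D^2\le C(s_*-s)_++C/K$.*
2. *Uniformly, $\tau_i/\tau=\theta_iU(p_i)+o(1)$ and $u/(2sK\tau)=U\mathbf v+o(1)$. Moreover $|\partial_p\tau_i|+\|\partial_pu\|_{C^1}\lesssim\tau\varepsilon^{-3}$.*
3. *$Q(w)+\sum_i\frac{\pi}{S_i-1}[w]_i^2\ge\frac cK\|w\|_{H^1}^2$ for all $w\in H^1(\Sigma;\mathbb R^m_0)$.*
4. *$\mathcal H=-2\Theta sK^2+O(K\log^2K)$. There are numbers $b_{ij}=b_{ji}=o(1)$, vanishing for non-interacting pairs, with*
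$$\nabla_i\mathcal H=2\sum_{j\ne i}(a_{ij}+b_{ij})\nabla_1G^\varepsilon(p_i,p_j)+O(K).$$

The proof compares two quadratic forms on $H^1(\Sigma;\mathbb R^m_0)$:
$$\mathsf b_p(w)=\frac1K\sum_i[w]_i^2,\qquad \mathsf b_*(w)=\int\mathbb Mw\cdot w\,d\mu .$$

**Lemma 3.2.** *On $\mathcal U$ we have $\|\mathsf b_p-\mathsf b_*\|\le C\delta$.*

*Proof.* Let $\|w\|_{H^1}=1$, $\rho=(\mathcal D+K^{-1})^{1/11}$ and $w^\rho(x)=\sigma_x^\rho(w)$. Testing with a bump function shows that a disc of radius $\rho$ contains at most $C(\rho^2+\mathcal D\rho^{-3})K\le C\rho^2K$ of the points. So (2.2) gives
$$\frac1K\sum_i|\sigma_{p_i}(w)-w^\rho(p_i)|^2\le C\rho^2\log^2K.$$
Also $\|w-w^\rho\|_{L^2(\mu)}\le C\rho$. Finally $\|w^\rho\|_{C^4}\le C\rho^{-5}$, so $\frac1K\sum(\alpha_i\cdot w^\rho(p_i))^2$ differs from $\mathsf b_*(w^\rho)$ by at most $C\mathcal D\rho^{-10}\le C\rho$. ∎

*Proof of Theorem 3.1.* **Step 1: existence.** Let $v_*=U\mathbf v$ and $\mathcal B_*=Q+\frac\pi{s_*}\mathsf b_*$. Diagonalize $\mathbb M$ and apply Lemma 2.1. This shows that $\mathcal B_*\ge0$, with kernel $\mathbb Rv_*$. Hence $\mathcal B_*$ is coercive on the $L^2$-orthogonal complement $v_*^\perp$.

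Write $u=2sK\tau\,v$, with $v=v_*+w$ and $w\in v_*^\perp$. We work in the ball $\|w\|_{H^1}+|s-s_*|\le\log^{-2}K$. There $[v]_i=\theta_iU(p_i)+o(1)$ by (2.2). The second equation of (3.1) becomes
$$S_i-\log S_i=sK-\log(sK)-\log[v]_i .$$
Its large root satisfies $K/S_i=1/s+O(1/K)$, in $C^1$ as a function of $(s,[v]_i)$. The first equation of (3.1) becomes
$$Q(v,\cdot)+\sum_i\frac\pi{S_i}[v]_i[\,\cdot\,]_i=0\quad\text{in }H^{-1}.\tag{3.2}$$
By Lemma 3.2, the left side is $C\delta$-close in $C^1$ to the map $(w,s)\mapsto Q(v,\cdot)+\frac\pi s\mathsf b_*(v,\cdot)$. That map vanishes at $(0,s_*)$. Its derivative there is invertible, because $\mathsf b_*(v_*)>0$. The inverse function theorem gives a unique solution in the ball. It is smooth in $p$, and $\|w\|_{H^1}+|s-s_*|\le C\delta$.

By (3.1),
$$u=-\sum_j\tau_j\alpha_j\int G(\cdot,x)\,d\sigma_{p_j}(x)+u^0,\tag{3.3}$$
where $Lu^0=0$ and $\|u^0\|_{C^1}\le CK\tau$. Hence $|\nabla w|\lesssim\varepsilon^{-1}$. Applying (2.2) with $\rho=\varepsilon^2$ gives $\|w\|_\infty=o(1)$.

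Since $\|\partial_x\sigma_x\|_{H^{-1}}\le C/\varepsilon$, differentiating (3.2) gives $|\partial_p\tau_i|+\|\partial_pu\|_{H^1}\lesssim\tau/\varepsilon$. Then $|L\partial_pu|\lesssim\tau\varepsilon^{-3}$, and (2) follows.

**Step 2: positivity.** The form $\mathcal B=Q+\sum\frac\pi{S_i}[\,\cdot\,]_i^2$ is $o(1)$-close to $\mathcal B_*$, so it is positive on $v_*^\perp$. Its kernel contains $v\notin v_*^\perp$. Hence $\mathcal B\ge0$. Also $\mathcal B+\mathsf b_p$ is uniformly coercive, being close to $\mathcal B_*+\mathsf b_*$. The form in (3) is at least $\mathcal B+\frac cK\mathsf b_p$, which proves (3).

Let $\mathbf w_l\in\mathbb R_0^m$ satisfy $\alpha_{l'}\cdot\mathbf w_l=\delta_{ll'}$. Test $\mathcal B\ge0$ with $\zeta=v_*+t\varphi U^{-1}\mathbf w_l$, where $\|\varphi\|_{H^4}\le1$ and $|t|\le1$. We have $\mathcal B_*(\zeta)\le Ct^2$. Since $U\le1$, with equality $\mu$-almost everywhere, we also have $\int U^2d(\mu_{l'}-\kappa_{l'}\mu)\le C/K$ for each $l'$. Therefore
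$$0\le\mathcal B(\zeta)\le\frac{2\pi\theta_l}{s_*}\,t\int\varphi\,d(\mu_l-\kappa_l\mu)+Ct^2+C(s_*-s)_++\frac CK .$$
Optimizing over $t$ and $\varphi$ completes (1).

**Step 3: the energy.** Define $\Phi$ by $\Phi(2tS)=2\pi t^2(S-\frac12)$, where $S=\log(2\varepsilon'/t)>1$. Then $\Phi'(2tS)=2\pi t$. So $u$ is a critical point of $\frac12Q(u)+\sum\Phi([u]_i)$. Testing (3.1) with $u$, and then differentiating the critical value, gives
$$\tfrac12Q(u)+\sum_i\Phi([u]_i)=-E,\qquad -\nabla_iE=2\pi\tau_i\,\nabla_x\sigma_x(\alpha_i\cdot u)\big|_{x=p_i}.\tag{3.4}$$
Insert (3.3). The term $j=i$ is $O(\tau^2)$, by (2.3) and the symmetry of $G^\varepsilon$. Since $E=(\pi\Theta+o(1))K\tau^2$, we obtain (4). ∎

## 4. Expansion of the area

Fix $P>0$, on which constants may now depend. Let $\mathcal U_P=\{p\in\mathcal U:d(p)>K^{-P}\}$. Since $e^{-CK}\le\tau\le e^{-cK}$, the number $\tau$ is smaller than every power of $\varepsilon$, while $|\log\tau|\lesssim1$.

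**Theorem 4.1.** *There is a smooth family of connected closed embedded surfaces $M(p)$, $p\in\mathcal U_P$, of the shape described in Theorem 1.2(1). Their area $\mathcal A(p)$ satisfies*
$$\big|\mathcal A-m|\Sigma|+E\big|+|\nabla(\mathcal A+E)|\lesssim\tau^2\varepsilon^{1/4},\qquad|\nabla E|\lesssim\tau^2 .$$
*If $\nabla\mathcal A(p)=0$, then $M(p)$ is minimal.*

### 4.1. The initial surface

On each sheet let $r$ be the distance to the centers of the necks attached to that sheet. These centers are $K^{-P}$-separated. By (3.3), the height $u_a$ of sheet $a$ satisfies $|\nabla^ju_a|\lesssim\tau\max(r,\varepsilon)^{-j}$.

Near a neck $i$ in layer $l$, put $u_+=u_{l+1}$, $u_-=u_l$ and $z_i=\frac12\sigma_{p_i}(u_++u_-)$. Write
$$u_\pm=z_i\pm\tau_i\big(\Gamma+\log(2/\tau_i)\big)+R_\pm .\tag{4.1}$$
By (3.1), $\sigma_{p_i}(R_\pm)=0$ and $|LR_\pm|\lesssim\tau$ on $\{r<K^{-P}/2\}$. Interior estimates give $\|R_\pm\|_{C^{1,1/2}}\lesssim\tau$ on $\{r<K^{-P}/4\}$. They also give $\varepsilon^j|\nabla^jR_\pm|\lesssim\tau\varepsilon$ on $\{r\le4\varepsilon\}$.

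Over $\{r\le2\varepsilon\}$ replace the graphs of $u_\pm$ by the catenoid
$$(y,z)=(\tau_i\cosh t\;\mathbf e,\ z_i+\tau_it),\qquad \mathbf e\in\mathbb S^1\subset T_{p_i}\Sigma .$$
Over $\{2\varepsilon\le r\le3\varepsilon\}$ interpolate the heights with a cutoff. Doing this at every neck produces a connected surface $M_0$. We call $\{|t|\le1\}$ the *core* of the neck.

Up to errors $o(\tau)$, each modification moves its two sheets toward each other, because $\Gamma\ge\log r$. By Theorem 3.1(2), $u_{l+1}-u_l\ge cK\tau$. So away from the necks of layer $l$, sheets $l$ and $l+1$ stay $cK\tau$ apart. Thus $M_0$ is embedded, with a tubular neighborhood of width $c\tau$.

Choose a smooth weight $\varrho$ on $M_0$, comparable to $\min(r,K^{-P})$ and equal to $r$ for $r\le K^{-P}/4$, so that $\varrho^{-2}g$ has bounded geometry. After multiplying $\varrho$ by a factor $1+O(\varepsilon)$, we may assume that the area element $d\mathfrak a$ of this metric equals $dt\,d\mathbf e$ on the cores. Its total mass is $O^*(1)$. Let $\|\cdot\|_j$ be the $C^{j,1/2}$ norm in this metric.

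For a normal field $f$, let $M_f$ be its exponential graph. We identify $f$ with a function. On sheets we use the upward normal, and on necks the normal which points upward for $t>0$. Define $\mathcal M(f)$ by
$$\tfrac d{d\varsigma}\big|_{\varsigma=0}|M_{f+\varsigma\zeta}|=-\int\mathcal M(f)\,\zeta\,d\mathfrak a,$$
and expand $\mathcal M(f)=\varrho^2H+\mathcal Lf+\mathcal N(f)$, where $H$ is the mean curvature of $M_0$. Rescaling locally by $\varrho\ge c\tau$ shows that
$$\|\mathcal N(f)-\mathcal N(f')\|_0\le C\tau^{-1}(\|f\|_2+\|f'\|_2)\|f-f'\|_2\qquad\text{if }\|f\|_2,\|f'\|_2\le c\tau .\tag{4.2}$$
Up to coefficients of size $O^*(\varepsilon)$,
$$\mathcal L=\partial_t^2+\Delta_{\mathbb S^1}+2\operatorname{sech}^2t\ \text{ on }\{r\le\sqrt\varepsilon\},\qquad\mathcal L=\varrho^2L\ \text{ on }\{r\ge\varepsilon\}.\tag{4.3}$$
Here $t$ is extended by the relation $r=\tau_i\cosh t$.

**Lemma 4.2.** *We have $\|\varrho^2H\|_0\lesssim\tau\varepsilon$ and $|M_0|=m|\Sigma|-E+O^*(\tau^2\varepsilon)$.*

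*Proof.* On $\{r\le2\tau_i\}$ the surface is minimal for the Euclidean metric, so $H=O^*(1)$.

The mean curvature of a graph has the form $a^{jk}(y,w,\partial w)\partial_{jk}w+b(y,w,\partial w)$. The $a^{jk}$ differ from the Euclidean coefficients by $O(r^2+|w|)$. Since $\Sigma$ is minimal, $b=O(|w|+|\partial w|)$. On the rest of the catenoid this gives $r^2|H|\lesssim\tau r$. The interpolation adds $O^*(\tau\varepsilon)$.

For $r\ge3\varepsilon$ we have $Lu_a=0$, and only the quadratic terms $O^*(\tau^2/\varepsilon)$ remain. The same bounds hold for scaled derivatives.

For the area, use (2.1) wherever $r\ge2\tau_i$. The parts with $r\le2\tau_i$ have their Euclidean area up to $O^*(\tau^3)$. Up to $O^*(\tau^2\varepsilon)$, the sheets contribute $\int(1+\frac12|\nabla u_a|^2-\frac12Vu_a^2)$ over $\{r\ge2\varepsilon\}$. To the same accuracy, the $i$-th catenoid exceeds the two removed discs by
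$$2\pi\tau_i^2\big(\log(4\varepsilon/\tau_i)-\tfrac12\big),$$
and those discs contribute $\tau_i^2\int_{r\le2\varepsilon}|\nabla\Gamma|^2=2\pi\tau_i^2\log(2\varepsilon/\varepsilon')$ to $\frac12Q(u)$. The difference of these two numbers is $\Phi([u]_i)$. Now apply (3.4). ∎

Fix a nonzero smooth $\zeta_0\ge0$ supported in $(-1,1)$, and put $Z_i=\zeta_0(t)\mathbf e$ on the $i$-th core. For $b\in\ker L$, let $Y_b=\varrho^2\chi_0b$ on every sheet. Here $\chi_0$ is a cutoff which vanishes for $r\le3\varepsilon$ and equals one for $r\ge4\varepsilon$. Call $f$ *constrained* if it is $L^2(d\mathfrak a)$-orthogonal to all $Z_i$ and $Y_b$.

**Lemma 4.3.** *For each $h$ there are a unique constrained $f$, and unique $c_i\in T_{p_i}\Sigma$ and $b\in\ker L$, with $\mathcal Lf=h+\sum c_i\cdot Z_i+Y_b$. Moreover $\|f\|_2\lesssim\|h\|_0$.*

*Proof.* See Appendix A. ∎

### 4.2. Proof of Theorem 4.1

By Lemmas 4.2 and 4.3 and (4.2), the contraction principle gives a unique constrained $f$ with $\|f\|_2\le\tau\sqrt\varepsilon$ and
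$$\mathcal M(f)=\sum_ic_i\cdot Z_i+Y_b .\tag{4.4}$$
It satisfies $\|f\|_2\lesssim\tau\varepsilon$. So $M(p)=M_f$ is embedded, and it is smooth in $p$ by the implicit function theorem. Since $|M_f|-|M_0|=O^*(\tau^2\varepsilon^2)$, the estimate for $\mathcal A$ follows.

**The forces.** For $\mathbf a\in T_{p_i}\Sigma$, let $F_i\cdot\mathbf a$ be the contribution of $c_i\cdot Z_i$ to the first variation of $M_f$ along the constant coordinate field $\mathbf a$. On the core this field has normal component $-\operatorname{sech}t\,(\mathbf a\cdot\mathbf e)+o(|\mathbf a|)$. Hence $|c_i|\le C|F_i|$.

The first variation vanishes along a Killing field with normal component $b$. The term $Y_b$ contributes $-(m+o(1))\|b\|_{L^2}^2$ to it. Therefore
$$\|b\|+\sum_i|c_i|\lesssim|F|:=\max_i|F_i| .\tag{4.5}$$

Now vary $p$ at unit speed. Identify nearby initial surfaces by $(t,\mathbf e)$ on the cores, using parallel frames, and by projection to $\Sigma$ near the support of $\chi_0$. At fixed $f$, Theorem 3.1(2) shows that the velocity of $M_f$ is $\dot p_i+O^*(\tau\varepsilon^{-3})$ on the $i$-th core. It is $O^*(\tau\varepsilon^{-3})$ on the support of $\chi_0$. Differentiating the constraints gives $\int\dot fZ_i\,d\mathfrak a=0$ and $\int\dot fY_b\,d\mathfrak a=O^*(\tau\|b\|)$. So by (4.4) and (4.5),
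$$\nabla_i\mathcal A=F_i+O^*(\varepsilon|F|).\tag{4.6}$$
If $\nabla\mathcal A=0$, then $F=0$, and $M_f$ is minimal by (4.4) and (4.5).

**Their values.** Let $X=\chi(r)\partial_{y^1}$, where $\chi=1$ for $r\le\sqrt\varepsilon$ and $\chi=0$ for $r\ge2\sqrt\varepsilon$. Apply $X$ to the $i$-th neck and its two sheets only. By (4.4), the first variation is $F_i^1+O^*(\varepsilon|F|)$. We also compute it directly.

The part $r\le2\tau_i$ contributes $O^*(\tau^3)$, since $\partial_yg_z=O^*(\tau)$ there. The rest consists of two graphs $w_\pm$, with $|w_\pm|+r|\nabla w_\pm|\lesssim\tau$. Split their area element as $dA+(J-1)dA$.

The first term contributes $-2\int_{r\le2\tau_i}\operatorname{div}X=O(\tau^3)$. The explicit $y$-derivative of the density of the second term is $O(w^2+(r+|w|)|\nabla w|^2)$, which integrates to $O^*(\tau^2\sqrt\varepsilon)$. What remains involves $\nabla\chi$. By (2.1) it equals
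$$\sum_\pm\int\Big(\tfrac12|\nabla w_\pm|^2\partial_1\chi-\partial_1w_\pm\,\nabla w_\pm\cdot\nabla\chi\Big)dy+O^*(\tau^2\sqrt\varepsilon).$$
On the support of $\nabla\chi$, (4.1) and the bound on $f$ give
$$\nabla w_\pm=\pm\tau_i\,y/r^2+\nabla R_\pm(p_i)+O^*(\tau\varepsilon^{1/4}).$$
By symmetry only the cross terms survive, and we obtain
$$F_i=2\pi\tau_i\nabla(R_+-R_-)(p_i)+O^*(\tau^2\varepsilon^{1/4}+\varepsilon|F|).$$
Since $\Gamma$ is radial, $\nabla_x\sigma_x(\Gamma)=O(\varepsilon)$ at $x=p_i$. So (3.4) and (4.1) show that $-\nabla_iE$ has the same leading term, with error $O^*(\tau^2\sqrt\varepsilon)$. That term is $O^*(\tau^2)$. Together with (4.6), this proves the theorem. ∎

## 5. An equilibrium of the Coulomb gas

**Theorem 5.1.** *There is $P$ such that $\mathcal A$ has a critical point in $\mathcal U_P$ for all large $K$.*

On $\mathcal C=\{p\in\Sigma^K:d(p)>0\}$ define
$$\Psi=\sum_{i\ne j}a_{ij}G(p_i,p_j),$$
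omitting non-interacting pairs. Define $\Psi^\varepsilon$ in the same way with $G^\varepsilon$.

### 5.1. Forces near a collision

**Lemma 5.2.** *There are $\beta,c>0$ with the following property. Suppose $0<d(p)\le cK^{-1/\beta}$, and let $b_{ij}=b_{ji}$ satisfy $|b_{ij}|\le c$. Then the vectors*
$$\mathsf f_i=\sum_{j\ne i}\big(a_{ij}\nabla_1G+b_{ij}\nabla_1G^\varepsilon\big)(p_i,p_j),$$
*summed over interacting pairs, satisfy $\max_i|\mathsf f_i|\ge cK^{-1/\beta}/d(p)$.*

*Proof.* Let $x_0$ be one point of a closest interacting pair. Let $n(\rho)$ count the necks in $\overline{B_\rho(x_0)}$. For $\beta\in(0,\frac12)$, choose $\rho\ge d(p)$ maximizing $\rho^{-\beta}n(\rho)$. Let $I$ be the set of necks in that disc, and let $n=|I|$. Then
$$\rho\le K^{1/\beta}d(p),\qquad n(t\rho)\le t^\beta n\quad(t\ge1).$$

In normal coordinates at $x_0$, let $X$ be the field $y$, cut off between the radii $\rho$ and $2\rho$. Write $X\mathcal G$ for the derivative of a kernel along $X$ in both variables. Then
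$$2\sum_i\mathsf f_i\cdot X(p_i)=\sum_{i\ne j}(a_{ij}XG+b_{ij}XG^\varepsilon)(p_i,p_j).$$
By (2.3), $|XG|+|XG^\varepsilon|\le C\min(1,\rho/\operatorname{dist})$. For pairs in $I$ we have $XG=-1+O(\rho)$.

Any other contributing pair has one member among the at most $2n$ necks in $B_{2\rho}(x_0)$. Its other member $j$ lies at a distance $t_j\rho>\rho$ from $x_0$. The pair contributes $O(1/t_j)$, and
$$\sum_{j\notin I}\frac1{t_j}=\int_1^\infty\frac{n(t\rho)-n}{t^2}\,dt\le\frac{\beta n}{1-\beta}.$$
Consequently
$$2\sum_i\mathsf f_i\cdot X(p_i)=-U(x_0)^2W(I)+O\big((\beta+\rho+\max|b_{ij}|)\,n^2\big).$$
For small $\beta$ and $c$, Lemma 2.2(1) makes the right side at least $c'n^2$ in absolute value. The left side is at most $Cn\rho\max|\mathsf f_i|$. ∎

### 5.2. The linking sets

In each packet, number the roots $1,\dots,m$. In each block, number the necks of layer $l$ by $1,\dots,m-l+1$. Attach each such neck $i$ to the root $i^*$ of its packet which has the same number. By Lemma 2.2(3), each root $j$ forms a molecule $I_j$ with the necks attached to it.

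For each type of packet, give its non-roots distinct numbers $\delta_i\in(0,\frac14)$ which increase with the layer. For a root $j$, let $d_j$ be the distance to the nearest other root. Define
$$\Pi_i(p)=\operatorname{dist}(p_i,p_{i^*})-\delta_i\,d_{i^*}\quad(i\text{ not a root}),\qquad\mathcal Z=\mathcal C\cap\Pi^{-1}(0).$$

**Lemma 5.3.** *For each $K$, the function $\Psi$ is bounded below on $\mathcal Z$.*

*Proof.* On $\mathcal Z$, all distances inside $I_j$ are comparable to $d_j$. All distances between $I_j$ and $I_k$ are comparable to $d_{jk}=\operatorname{dist}(p_j,p_k)$. Since $U$ is Lipschitz, $\Psi$ differs by a bounded function from
$$\sum_jU(p_j)^2\Big(W(I_j)\log\frac1{d_j}+\sum_{k\ne j}q(I_j)\cdot q(I_k)\log\frac1{d_{jk}}\Big),$$
where $j$ and $k$ run over the roots. By Lemma 2.2(2), each term of the inner sum is bounded below. By the same lemma, the term with $d_{jk}=d_j$ compensates for $W(I_j)\log(1/d_j)$. ∎

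Now consider one packet in the plane. Fix its roots at $1,\dots,m\in\mathbb C$, and let $x\in\mathbb C^n$ list the other positions. Let $d(x)\le1$ be the least distance between interacting necks, and put
$$\psi(x)=-\sum_{i\ne j}q_i\cdot q_j\log|x_i-x_j|,\qquad\Pi^0_i(x)=|x_i-x_{i^*}|-\delta_i .$$

**Lemma 5.4.** *There is a compact set $\mathcal P\subset\mathbb C^n$ such that, with $\mathcal P_0=\mathcal P\cap\{d=0\}$:*

1. *$\psi\le C+c\log d$ on $\mathcal P\setminus\mathcal P_0$.*
2. *$\Pi^0$ induces a nonzero map $H_n(\mathcal P,\mathcal P_0)\to H_n(\mathbb R^n,\mathbb R^n\setminus0)$.*

*Proof.* **Step 1: a compactification.** Let $X\subset\mathbb C^n$ be the set where all positions are distinct. We use its Fulton–MacPherson compactification $\overline X$ relative to the fixed points $1,\dots,m,\infty$ [KiS]. Its properties are as follows.

- $\overline X$ is a smooth projective blow-up of $(\mathbb P^1)^n$, and $\overline X\setminus X$ is a divisor with simple normal crossings.
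- The components $D_I$ of this divisor are indexed by the sets $I$ of at least two points containing at most one fixed point. Generically, $D_I$ is the exceptional divisor over the locus where the points of $I$ coincide.
- Over $\mathbb C^n$, the divisor of $x_i-x_j$ is $\sum_{I\ni i,j}D_I$.

**Step 2: a rational form.** In each block let $x^l$ be the list of positions in layer $l$, and let $x^1=(1,\dots,m)$. Write $\mathsf V$ for the Vandermonde product. Define
$$\omega=\prod_{\text{blocks}}\ \prod_{l=2}^{\text{depth}}\frac{\mathsf V(x^{l-1})\,\mathsf V(x^l)}{\prod_{a,b}(x^l_a-x^{l-1}_b)}\ dx_1\wedge\dots\wedge dx_n .$$
The torus $T=(\Pi^0)^{-1}(0)$ lies in $X$. Integrate $\omega$ over it, starting from the deepest layer. The circle of $x_a^l$ encloses only the pole $x_a^{l-1}$. The multiple residue of the $l$-th factor at these poles is $\pm1$. Hence
$$\int_T\omega=\pm(2\pi\sqrt{-1})^n\ne0.\tag{5.1}$$

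**Step 3: the poles.** Consider a set of necks with $k_1$ roots, and with $k_l$ necks in layer $l$ of a given block. The total degree of the factors of $\omega$ internal to the set, plus the number of its non-roots, is
$$\operatorname{ex}=\sum_{\text{blocks}}\sum_{l=2}^{\text{depth}}\Big[\binom{k_{l-1}}2+\binom{k_l}2-k_{l-1}k_l+k_l\Big]=\sum_{\text{blocks}}\sum_{l=2}^{\text{depth}}\frac{(k_l-k_{l-1})(k_l-k_{l-1}+1)}2 .$$
Each summand is nonnegative, and it vanishes exactly when $k_l-k_{l-1}\in\{0,-1\}$. Rescaling the colliding points gives the order of $\omega$ along $D_I$.

- *$I$ contains a root.* The order is $\operatorname{ex}(I)-1$. A pole forces $1=k_1\ge k_2\ge\cdots$ in every block. Then $I$ is a molecule, so $W(I)<0$.
- *$I$ contains no fixed point.* The order is $\operatorname{ex}(I)-2$. Here $k_1=0$. An increase of $k_l$ by one costs $1$, and a larger increase costs at least $3$. So a pole forces $I$ to consist of single necks from consecutive layers of one block. Then $W(I)=-2\sum\theta_l\theta_{l+1}<0$.
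- *$I$ contains $\infty$.* The whole packet has $\operatorname{ex}=0$. So the order is $\operatorname{ex}(I^c)-1$, where $I^c$ is the set of necks staying finite. In a block meeting $I$, at the first layer which meets $I$, the counts of $I^c$ drop by at least two. So there is no pole.

Let $D_-$ be the union of the polar divisors, and $D_+$ the union of the other $D_I$. We have shown that $W(I)<0$ for every $D_I\subset D_-$, and that all divisors at infinity lie in $D_+$.

**Step 4: duality.** Let $Y$ be the real oriented blow-up of $\overline X$ along all the $D_I$. It is a compact oriented manifold with corners, with interior $X$. Its boundary is the union of the preimages $Y_\pm$ of $D_\pm$. Pushing along collars shows that
$$H_*(Y\setminus Y_\mp,\,Y_\pm\setminus Y_\mp)\cong H_*(Y,Y_\pm).$$

The form $\omega$ is smooth and closed on $Y\setminus Y_-$. It vanishes on the faces of $Y_+$, because a holomorphic $n$-form restricts to zero on a divisor. By (5.1) and Stokes' theorem, $[T]\ne0$ in $H_n(Y,Y_+)$.

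Lefschetz duality gives $H^n(Y,Y_-)\cong H_n(Y,Y_+)$ [H, Theorem 3.43], and it takes the Thom class of $T$ to $\pm[T]$. So that class is nonzero. Since $T$ is a regular level set of $\Pi^0$, the class is the pullback of a generator of $H^n(\mathbb R^n,\mathbb R^n\setminus0)$. Hence $\Pi^0$ has nonzero degree on some relative $n$-cycle of $(Y\setminus Y_+,Y_-\setminus Y_+)$. Let $\mathcal P$ be the image of its support in $\mathbb C^n$. Every polar cluster contains an interacting pair, so (2) holds.

Near a point of $\overline X\setminus D_+$, let $t_I$ be local equations of the divisors through that point. Then
$$\psi=-\sum_IW(I)\log|t_I|+O(1),\qquad\log d\ge\sum_I\log|t_I|-C .$$
All these $W(I)$ are negative. The support of the cycle is compact, so (1) follows. ∎

### 5.3. Proof of Theorem 5.1

Take $P=1/\beta+5$, with $\beta$ from Lemma 5.2. On $\mathcal U_P$ put $\mathcal T=\Theta K\log(m|\Sigma|-\mathcal A)$. Choose $C^1$ cutoffs $\chi_1,\chi_2:\Sigma^K\to[0,1]$ as follows.

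- $\chi_1$ is supported in $\mathcal U$, equals one where $\mathcal D\le\frac12K^{-1/60}$, and has $|\nabla\chi_1|\le K$.
- $\chi_2$ is supported in $\{d>K^{-P}\}$, equals one where $d\ge2K^{-P}$, and has $|\nabla\chi_2|\lesssim1$.

Define on $\mathcal C$
$$\mathcal F=\Psi+\chi_1(\mathcal H-\Psi^\varepsilon)+(1-\chi_1)K^3+\chi_1\chi_2\,(\mathcal T-\mathcal H-\Psi+\Psi^\varepsilon).$$
By Theorem 4.1, the last term is $o(1)$ in $C^1$. The difference $\mathcal F-\Psi$ extends to a $C^1$ function on $\Sigma^K$. Where $\chi_1=\chi_2=1$, we have $\mathcal F=\mathcal T$.

**Step 1: compactness.** By Theorem 3.1(4),
$$\nabla_i\mathcal F=2\sum_{j\ne i}\big(a_{ij}\nabla_1G+\chi_1b_{ij}\nabla_1G^\varepsilon\big)(p_i,p_j)+O(K^4+K|\log d|).$$
Lemma 5.2 therefore gives
$$d\,|\nabla\mathcal F|\ge cK^{-1/\beta}\qquad\text{where }d\le2K^{-P}.\tag{5.2}$$
Give $\mathcal C$ a smooth metric comparable to $d^{-2}$ times the product metric. It is complete, and by (5.2) $\mathcal F$ satisfies the Palais–Smale condition in it.

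**Step 2: linking.** Choose a center $o_\gamma$ for each packet and for each spare root, independently with law $\mu$. If all necks are placed at their centers, the expectation of $\mathcal D^2$ is $O(1/K)$. The probability that some two centers lie within $K^{-2}$ is $O(K^{-2})$. So we can fix $K^{-2}$-separated centers with $\mathcal D\le CK^{-1/2}$.

Place each spare root at its center. Place the packet $\gamma$ by the map $\exp_{o_\gamma}(K^{-3}\,\cdot)$, letting its configuration $x^\gamma$ range over the set of Lemma 5.4. This defines a compact product set $\mathbf P\subset\Sigma^K$.

On $\mathbf P$ we have $\mathcal D\le CK^{-1/2}$, so $\chi_1=1$. By Theorem 3.1,
$$\mathcal H\le-2\Theta s_*K^2+CK^{2-1/22}\log^2K .$$
Pairs with different centers contribute $o(1)$ in total to $\Psi-\Psi^\varepsilon$. The pairs inside the packet $\gamma$ contribute
$$U(o_\gamma)^2\psi(x^\gamma)+o(1)\,|\log d(x^\gamma)|+O(\log^2K)\le C\log^2K+c\log d(x^\gamma).$$
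Hence
$$\mathcal F\le\ell_+:=-2\Theta s_*K^2+K^{2-1/24}\quad\text{on }\mathbf P\cap\mathcal C,$$
and $\mathcal F\to-\infty$ on this set as $d\to0$.

On $\mathbf P$, each component of $K^3\Pi$ is uniformly $o(1)$-close to the corresponding $\Pi^0_i$. Also $|\Pi^0|\ge c$ on each $\mathcal P_0$. Taking cross products in Lemma 5.4(2), we get a class in $H_*(\mathbf P,\mathbf P\cap\{d=0\})$ on which $\Pi$ has nonzero degree. By excision, the same holds for the pair $(\mathbf P\cap\mathcal C,\ \mathbf P\cap\{0<d<t\})$ for every small $t>0$.

By Lemma 5.3 we can choose $\ell_-<\min(\ell_+,\inf_{\mathcal Z}\mathcal F)$. Then $\Pi\ne0$ on $\{\mathcal F\le\ell_-\}$. For small $t$, our pair lies in $(\{\mathcal F\le\ell_+\},\{\mathcal F\le\ell_-\})$. So the latter pair has nonzero homology.

If $\mathcal F$ had no critical value in $[\ell_-,\ell_+]$, the deformation lemma [Ch, Ch. I, §3] would deformation retract the larger sublevel set onto the smaller. Thus $\mathcal F$ has a critical point $p$ with $\mathcal F(p)\le\ell_+$.

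**Step 3: the cutoffs are inactive.** By (5.2), $d(p)>2K^{-P}$. Hence $|\Psi(p)|\le CK^2\log K$ and $\Psi(p)-\Psi^\varepsilon(p)=o(1)$. So at $p$,
$$\chi_1\mathcal H+(1-\chi_1)(K^3+\Psi)\le\ell_++1<0 .$$
This forces $\chi_1>0$ and $\mathcal H\le\ell_++1$. By Theorem 3.1(4), $s\ge s_*-CK^{-1/24}$. By Theorem 3.1(1),
$$\mathcal D(p)\le CK^{-1/48}<\tfrac12K^{-1/60}.$$
So $\mathcal F=\mathcal T$ near $p$, and $\nabla\mathcal A(p)=0$. ∎

### 5.4. Proofs of the main results

*Proof of Theorem 1.2.* Let $M_K=M(p)$, with $p$ from Theorem 5.1. By Theorem 4.1 it is minimal, embedded and of the stated shape. Its area is $m|\Sigma|-(1+o(1))E$, and $\log E=-(2s_*+o(1))K$. Outside the necks, whose total area tends to zero, it consists of $m$ graphs whose heights and slopes tend to zero. This gives varifold convergence. Statement (3) holds because $\mathcal D(p)\to0$. ∎

*Proof of Corollary 1.3.* One direction is Theorem 1.2. For the other, let $\Sigma$ be stable, with first Jacobi eigenfunction $\varphi>0$. If the eigenvalue is positive, the graphs of $t\varphi$ foliate a neighborhood of $\Sigma$, with mean curvature vectors pointing toward $\Sigma$. If it is zero, (K) gives a transverse Killing field, whose flow foliates a neighborhood by minimal leaves.

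In both cases the maximum principle shows that a connected closed minimal surface in this neighborhood is a leaf. By the monotonicity formula, connected minimal surfaces converging to $m\Sigma$ eventually lie in every neighborhood of $\Sigma$. Their areas would then tend to $|\Sigma|$, a contradiction. ∎

*Proof of Corollary 1.4.* Closed minimal surfaces in $\mathbb S^3$ are unstable. Condition (K) is classical for the equator and the Clifford torus, and it is proved in [KW] for $\xi_{\gamma,1}$ with $\gamma\ge2$.

Self-shrinkers are the minimal surfaces of the metric $e^{-|x|^2/4}\delta$. For the sphere of radius $2$, the Jacobi operator is a positive multiple of $\Delta+1$, and $-\Delta$ has eigenvalues $j(j+1)/4$. So this sphere is unstable and nondegenerate.

In all these cases $M_K$ has genus $m\operatorname{genus}(\Sigma)+K-m+1$, which takes every large value. ∎

## Appendix A. The linear estimate

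*Proof of Lemma 4.3.* The problem is Fredholm of index zero, so it suffices to bound solutions. Put
$$\Xi=\|h\|_0+\sqrt\varepsilon\,(\|f\|_2+\|b\|).$$
We show that $\|f\|_2+\|b\|+\sum|c_i|\lesssim\Xi$. The lemma then follows by absorption.

**Step 1: the necks.** Work on the cylinder $|t|\le t_1$, where $\tau_i\cosh t_1=\sqrt\varepsilon$; thus $t_1\le CK$. By (4.3),
$$(\partial_t^2+\Delta_{\mathbb S^1}+2\operatorname{sech}^2t)f=c_i\cdot Z_i+O(\Xi).$$
Expand $f$ in angular modes.

*Mode zero.* By variation of constants, this mode is
$$A_i\tanh t+B_i(t\tanh t-1)+O^*(\Xi),\qquad|A_i|+|B_i|\le C\|f\|_2.\tag{A.1}$$

*Mode one.* Write it as $\operatorname{sech}t\;\mathbf g(t)\cdot\mathbf e$. Then
$$(\mathbf g'\operatorname{sech}^2t)'=(c_i\zeta_0+O(\Xi))\operatorname{sech}t,$$
and $\mathbf g'\operatorname{sech}^2t=O(e^{-t_1}\|f\|_2)$ at both ends. Integrating over the whole interval gives $|c_i|\le C\Xi$. Integrating from the nearer end gives $|\mathbf g'|\le C(e^{|t|}\Xi+e^{2|t|-t_1}\|f\|_2)$. The constraint then gives $|\mathbf g(0)|\le C\Xi$. So this mode is $O(\Xi+e^{|t|-t_1}\|f\|_2)$.

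*Higher modes.* Their $L^2(\mathbb S^1)$ norm $\mathsf n(t)$ satisfies $\mathsf n''\ge2\mathsf n-C\Xi$ where it is positive. By the maximum principle it obeys the same bound as mode one.

For $r\le8\varepsilon$ we have $e^{|t|-t_1}\le C\sqrt\varepsilon$. By Schauder estimates, (A.1) therefore describes $f$ itself in $C^{2,1/2}$ on $\{r\le6\varepsilon\}$.

**Step 2: the sheets.** On $\{\varepsilon\le r\le6\varepsilon\}$, the upward components of $f$ on the two sheets equal
$$A_i\pm B_i\big(\Gamma+\log(2/\tau_i)-1\big)$$
up to $O^*(\Xi)$. Use these expressions for $r\le\varepsilon$, keep $f$ for $r\ge2\varepsilon$, and interpolate in between. This defines $\tilde f:\Sigma\to\mathbb R^m$. By (4.3),
$$L\tilde f=2\pi\sum_iB_i\alpha_i\sigma_{p_i}+b\,(1,\dots,1)+\mathcal R,\qquad[\tilde f]_i=2B_i(S_i-1),$$
where $|\mathcal R|\lesssim\Xi\max(r,\varepsilon)^{-2}$ on each sheet. Summing (2.2) over dyadic scales gives $\|\mathcal R\|_{H^{-1}}\lesssim\Xi$.

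The sum $\bar f$ of the components satisfies $L\bar f=mb+O^*(\Xi)$ in $H^{-1}$. Pairing with $b$ gives $\|b\|\lesssim\Xi$. By the constraint, the projection of $\bar f$ to $\ker L$ is $O^*(\varepsilon\|f\|_2)$. Hence $\|\bar f\|_{H^1}\lesssim\Xi$.

The $\mathbb R^m_0$-component $w$ of $\tilde f$ satisfies
$$Q(w)+\sum_i\frac\pi{S_i-1}[w]_i^2\lesssim\Xi\,\|w\|_{H^1}.$$
So $\|w\|_{H^1}\lesssim\Xi$ by Theorem 3.1(3).

By (2.2), $|A_i|+|B_i|\lesssim\Xi$. The means of $|f|$ over unit balls of $\varrho^{-2}g$ satisfy the same bound. Schauder estimates now give $\|f\|_2\lesssim\Xi$. ∎
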